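\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\MM}{\mathbb M}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\Aut}{Aut}

\title{On Kueker's conjecture without stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kueker conjectured that a countable theory whose uncountable models are all $\aleph_0$-saturated is categorical in $\aleph_0$ or in $\aleph_1$. We prove this for $NIP$ theories, for theories eliminating $\exists^\infty$, for simple theories, and for theories in which some finite set has infinite definable closure. The general case is reduced to the elimination of $\exists^\infty$, which we leave open.
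\end{abstract}

\section*{Introduction}

If a countable complete theory is categorical in $\aleph_0$ or in $\aleph_1$, then all its uncountable models are $\aleph_0$-saturated. Kueker's conjecture asserts the converse. Buechler \cite{Bue} proved it for superstable theories. Hrushovski \cite{Hru} proved it for stable theories, for theories interpreting an infinite linear order, and for theories with Skolem functions. Shami \cite{Sha} showed that a simple counterexample would eliminate $\exists^\infty$. Tanovi\'c \cite{Tan} showed that a counterexample with $\dcl(\emptyset)$ infinite would have a strongly minimal formula and would not have the strict order property. This gives the conjecture for $NIP$ theories with $\dcl(\emptyset)$ infinite. The present paper shows that no counterexample can eliminate $\exists^\infty$ or have a strongly minimal formula, and it removes the hypothesis on $\dcl(\emptyset)$ from the $NIP$ case.

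Our method uses germs, as does Simon's work on dp-minimal ordered structures \cite{Sim}. There, cofinal sets are played against intervals to show that a definable family has only finitely many germs at $+\infty$ (\cite{Sim}, 2.1 and 2.9), and the structure of a definable set is then read from its germs. We take germs along a fibration over a strongly minimal set, so that ``eventually'' means ``on the generic fibre''. A family may now have infinitely many germs, but each germ is determined by what happens on finitely many fixed fibres. The germs therefore form a simpler set than the one we started from, and this allows an induction with no assumption on the ambient theory.
\\

Section 1 collects the constructions of models that we need. In Section 2, we study germs and prove the conjecture for theories with a strongly minimal formula.

In Section 3, we show that such a formula exists whenever $\exists^\infty$ is eliminated, or there is a definable notion of small set. The cases of simple theories and of infinite definable closure follow.

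Section 4 deals with orders, and gives the conjecture for all $NIP$ theories.

\section{Preliminaries on Kueker theories}

Theories are countable and complete, with infinite models. We work in a monster model $\MM$ with imaginaries, and tuples are finite. For $R\subseteq X\times Y$ and $y\in Y$, we write $R_y=\{x:(x,y)\in R\}$.

\begin{defi}
A \emph{Kueker theory} is a theory which is not $\aleph_0$-categorical, and whose uncountable models are all $\aleph_0$-saturated.
\end{defi}

The conjecture says that Kueker theories are $\aleph_1$-categorical. Naming a finite tuple keeps a theory Kueker. If the expansion is $\aleph_1$-categorical then so is the original theory, since each of its uncountable models realizes the type of the tuple. We will name finite tuples freely.

An Ehrenfeucht--Mostowski model of size $\aleph_1$ realizes countably many types over $\emptyset$, so a Kueker theory is small. Hence over a finite set the isolated types are dense and there is a prime model. There is also a non-isolated type over every finite set.

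A $B$-definable set is \emph{almost algebraic over $B$} if every isolated type over $B$ in it is algebraic. It is \emph{almost minimal over $B$} if, in addition, it contains exactly one non-algebraic type over $B$. In a small theory, an infinite set which is almost algebraic over a finite $B$ has a subset which is almost minimal over $B$: isolate a type of Cantor--Bendixson rank one.

The first lemma is essentially from \cite{Hru}.

\begin{lemma}\label{dense}
Let $T$ be a Kueker theory, $A$ finite and $M$ prime over $A$.
\begin{enumerate}
\item No proper elementary extension of $M$ is atomic over $A$.
\item Let $X$ be $A$-definable, and let $\mathcal I$ be a family of definable sets containing the singletons but not $X$. Then there are a finite $B$ with $A\subseteq B\subseteq M$ and a $B$-definable $Y\subseteq X$ such that $Y\notin\mathcal I$, while the locus of every isolated type over $B$ in $Y$ belongs to $\mathcal I$.
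\end{enumerate}
In particular, $X$, if infinite, has a subset which is almost minimal over some finite $B\subseteq M$.
\end{lemma}
\begin{proof}
(1) Otherwise there is a countable such extension, and it is isomorphic to $M$ over $A$. Iterating $\omega_1$ times gives an uncountable model atomic over $A$, which is not $\aleph_0$-saturated.

(2) Write $M$ as the union of finite sets $A=B_0\subseteq B_1\subseteq\cdots$. If (2) fails, we can choose an increasing sequence of isolated types $p_n\in S(B_n)$ in $X$ whose loci are not in $\mathcal I$. Let $c$ realize their union. Then $c\notin M$, and $M\cup\{c\}$ is atomic over $A$. This countable set lies in an atomic model, contradicting (1).

For the last assertion, take for $\mathcal I$ the finite sets.
\end{proof}

Let $A$ be finite, and let $C\subseteq\acl(A)$ be an infinite $\Aut(\MM/A)$-invariant subset of one sort. A \emph{$C$-type} is a type all of whose formulas have infinitely many solutions in $C$. The $C$-types over a given set form a closed set. We call $(a_1,\dots,a_n)$ a \emph{generic $C$-sequence over $A$} if each $\tp(a_i/Aa_{<i})$ is a $C$-type which is isolated among $C$-types. The next lemma adapts Tanovi\'c's almost atomic models \cite{Tan} from constants to algebraic elements.

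\begin{lemma}\label{key}
Let $T$ be a Kueker theory, with $A$ and $C$ as above. For every tuple $b$ there is a generic $C$-sequence $\bar a$ over $A$ such that $\tp(b/A\bar a)$ is isolated.
\end{lemma}
\begin{proof}
Call a finite set $B\supseteq A$ \emph{good} if it contains a generic $C$-sequence $\bar a$ with $\tp(B/A\bar a)$ isolated. Call an arbitrary set good if each of its finite subsets lies in a finite good subset. The set $A$ is good, and unions of chains of good sets are good. It suffices to build an uncountable good model, since such a model realizes $\tp(b/A)$.

Let $S$ be countable and good, and write it as an increasing union of finite good sets $B_n$. A consistent formula over $S$ has a solution $z$ whose type over $B_n$ is isolated for all large $n$, and then $S\cup\{z\}$ is good. Thus $S$ lies in a countable good model.

It remains to find, given a countable good model $N=\bigcup B_n$, a point $d\notin N$ with $N\cup\{d\}$ good. We construct decreasing $B_n$-definable sets $X_n$, each meeting $C$ in an infinite set. Let $X_0$ be the sort of $C$, and suppose that $X_n$ is defined by $\chi(y,B_{n+1})$. Let $\bar a$ witness that $B_{n+1}$ is good, and let $\xi(w,\bar a)$ isolate $\tp(B_{n+1}/A\bar a)$. The formula $\exists w(\xi(w,\bar a)\wedge\chi(y,w))$ belongs to some $C$-type $s$ over $A\bar a$ which is isolated among $C$-types, say by $\sigma(y)$. Choose $\xi'(w,\bar a,y)$, implying $\xi(w,\bar a)\wedge\chi(y,w)$, which isolates a complete type in $w$ over $A\bar ay$ when $y\models s$. Let $X_{n+1}$ be defined by $\sigma(y)\wedge\xi'(B_{n+1},\bar a,y)$.

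Infinitely many $c\in C$ satisfy $\sigma(c)\wedge\exists w\,\xi'(w,\bar a,c)$. Moving the witness $w$ to $B_{n+1}$ by an automorphism over $A\bar a$ sends such a $c$ into $X_{n+1}$. Since orbits in $C$ are finite, $X_{n+1}\cap C$ is infinite.

Now let $d$ realize a $C$-type over $N$ containing all the $X_n$. Then $d\notin N$. At stage $n$ we have $d\models s$, so $\bar ad$ witnesses that $B_{n+1}\cup\{d\}$ is good.
\end{proof}

\begin{defi}
Let $N$ be a countable model of any theory, and $Y$ an infinite $N$-definable set.
\begin{itemize}
\item $N$ is \emph{tight over $Y$} if every proper elementary extension of $N$ has new points in $Y$.
\item An $N$-definable set $X$ has \emph{level} $0$ if it is finite. For $\alpha>0$, it has level $\le\alpha$ if there are $n\ge1$ and an $N$-definable $R\subseteq X\times Y^n$ such that $X=\bigcup_{y\in Y^n}R_y$, and $R_y$ has level $<\alpha$ for each $y\in Y(N)^n$.
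\end{itemize}
\end{defi}

Levels are a transfinite form of co-analysability \cite{HeHM}. Note that only the fibres over points of $N$ are constrained.

\begin{lemma}\label{level}
The sets of level $\le\alpha$ are closed under $N$-definable subsets and images, finite unions and finite products. If $N$ is tight over $Y$, then every $N$-definable set has a level.
\end{lemma}
\begin{proof}
The first assertion follows by induction on $\alpha$, performing each operation on the fibres.

Suppose that $X$ has no level, and enumerate the $N$-definable relations $R\subseteq X\times Y$. We can choose a decreasing sequence of subsets of $X$ without a level such that, for each $R$, one of them is either disjoint from $\bigcup_{y\in Y}R_y$ or contained in some $R_y$ with $y\in Y(N)$. Let $c\notin N$ lie in all these sets. Every non-empty $Nc$-definable subset of $Y$ then meets $N$. By the omitting types theorem, some model containing $Nc$ has no new point in $Y$.
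\end{proof}

\begin{lemma}\label{tight}
In a Kueker theory, let $Y$ be infinite and almost algebraic over a finite set $B$. Then some countable $N\supseteq B$ with $Y(N)\subseteq\acl(B)$ is tight over $Y$.
\end{lemma}
\begin{proof}
Otherwise, starting from the prime model over $B$, we get an elementary chain of length $\omega_1$ whose union omits every non-algebraic type over $B$ in $Y$.
\end{proof}

\section{Germs over a strongly minimal set}

Throughout this section, $D$ is a $\emptyset$-definable strongly minimal set with infinitely many points in $\acl(\emptyset)$. The ambient theory is arbitrary until Theorem \ref{sm}. Levels and tightness refer to $D$.

We use the following standard facts (see \cite{TZ}). A formula $\delta(y,w)$ with $y$ ranging over $D^n$ is stable, whatever the sort of $w$. A subset of $D^n$ definable over $B$ is definable over $D\cap\acl(B)$, by stable embeddedness and weak elimination of imaginaries. A type in $D^n$ over a model $M$ has a unique global non-forking extension. This extension is finitely satisfiable in $M$, it is the generic type of a set of Morley degree one defined over $D(M)$, and its Morley sequences are totally indiscernible.

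The first lemma is a variant of the coding of germs in \cite{HHM}.

\begin{lemma}\label{germ}
Let $f=f_b$ be a $b$-definable function on $D^n$, with values in any sort.
\begin{enumerate}
\item Let $p$ be the generic type of a subset of $D^n$ of Morley degree one, defined over a tuple $e$ from $D$. Let $(y_i)_{i<\omega}$ be a Morley sequence of $p$ over $be$. Then $f(y_k)\in\dcl(e,y_{\le k},f(y_0),\dots,f(y_{k-1}))$ for some $k$.
\item The function $f$ is definable over a finite subset of $D\cup f(D^n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By stability, there is $l$ such that no instance of $f_w(y)=f_{w'}(y)$ holds on $l$ terms of a Morley sequence of $p$ and fails on $l$ others. Assume that (1) fails. For $l\le k\le 2l$, we construct $b_k\equiv_e b$ and a sequence $z_0,\dots,z_{k-1}$, which is a Morley sequence of $p$ over $be$ and also over $b_ke$, such that $f_{b_k}(z_i)=f_b(z_i)$ exactly when $i<l$. The case $k=2l$ is a contradiction.

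Start with $b_l=b$. Given $b_k$, let $z_k$ realize $p$ over everything chosen so far. Since (1) fails, $b_k$ has a conjugate $b'$ over $e,z_{\le k},f_{b_k}(z_0),\dots,f_{b_k}(z_{k-1})$ such that $f_{b'}(z_k)\neq f_{b_k}(z_k)$. One of these two values differs from $f_b(z_k)$, and we take for $b_{k+1}$ the corresponding parameter.

(2) We prove this for the restriction of $f$ to a definable $W\subseteq D^n$, by induction on the Morley rank of $W$. We may assume that $W$ has degree one. By (1), some function definable over a finite subset of $D\cup f(W)$ agrees with $f$ outside a subset $W'\subseteq W$ of smaller rank. The set $W'$ is definable over $D$, and the induction hypothesis applies to it.
\end{proof}

\begin{cor}\label{uniform}
Let $M$ be a model and $(f_b)$ an $M$-definable family of functions on $D^n$, where $n\geq1$.
\begin{enumerate}
\item There are $k$ and finitely many $M$-definable functions $g$ such that every $f_b$ is of the form $y\mapsto g(y,\bar y,f_b(\bar y))$, for one of these $g$ and some $\bar y\in(D^n)^k$.
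\item Let $p$ be the global non-forking extension of a type in $D^n$ over $M$. There are finitely many pairs $(g,\bar y)$, with $g$ an $M$-definable function and $\bar y$ a tuple from $D(M)^n$, such that for every $b$, one of the formulas $f_b(y)=g(y,\bar y,f_b(\bar y))$ belongs to $p$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (1) follows from \ref{germ}(2) by compactness. For (2), fix $b$. By \ref{germ}(1), there is $g$ such that the formula belongs to $p$ when $\bar y$ is a Morley sequence of $p$ over $Mb$. This is a definable condition on $(b,\bar y)$, so by finite satisfiability it holds for some $\bar y$ in $M$. Now apply compactness to $b$.
\end{proof}

Fix a countable model $M$. For an $M$-definable set $X$ and a formula $\phi(x,w)$ over $M$, let $X^\phi$ be the definable set of codes of the sets $\phi(X,b)$, as $b$ ranges over $\MM$.

\begin{lemma}\label{trace}
If $X$ has level $\le\alpha$, then so does $X^\phi$.
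\end{lemma}
\begin{proof}
We argue by induction, the case $\alpha=0$ being clear. Let $R\subseteq X\times D^n$ witness the level of $X$, and let $f_b(y)$ be the code of $\phi(R_y,b)$. The function $f_b$ determines $\phi(X,b)$. Apply \ref{uniform}(1). For $\bar y=(y_1,\dots,y_k)$, let $P_{\bar y}$ consist of the codes of those $\phi(X,b)$ for which $f_b$ is given by one of the functions $g$ and this $\bar y$. The sets $P_{\bar y}$ cover $X^\phi$. When $\bar y$ is in $M$, the set $P_{\bar y}$ is a finite union of $M$-definable images of subsets of $R_{y_1}^\phi\times\dots\times R_{y_k}^\phi$. So it has level $<\alpha$, by the induction hypothesis and \ref{level}.
\end{proof}

A \emph{ladder in $M$} consists of a formula $\phi$ over $M$ and infinite sequences $(a_i)$, $(b_j)$ in $M$ such that $\phi(a_i,b_j)$ holds for $i<j$ and fails for $i>j$. Negating $\phi$ exchanges the roles of the two sequences.

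\begin{prop}\label{ladder}
If $M$ is tight, then there is no ladder in $M$.
\end{prop}
\begin{proof}
Otherwise, by \ref{level}, choose a ladder whose sequence $(a_i)$ lies in a set $X$ of least possible level $\alpha$. Clearly $\alpha>0$. Take $R$ and $f_b$ as in the previous proof, and $y_i\in D(M)^n$ with $a_i\in R_{y_i}$. Passing to a subsequence, we may assume that $\tp(y_i/M)$ converges to a type $p$.

By \ref{uniform}(2), we may also assume that a single pair $(g,\bar y)$ works for all the $b_j$. Put $\tau_j=f_{b_j}(\bar y)$. By \ref{trace} and \ref{level}, the $\tau_j$ lie in one set of level $<\alpha$. The set
\[E_j=\{y\in D^n: f_{b_j}(y)\ne g(y,\bar y,\tau_j)\}\]
is not in $p$, so it contains only finitely many terms of the sequence $(y_i)$. By Ramsey's theorem, we may assume that $y_i\notin E_j$ for $i>j$, and that the truth value of $y_i\in E_j$ is constant for $i<j$. The sets $E_j$ are instances of a stable formula, so this value is false.

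Let $\psi(x,y;\tau)$ say that $x$ belongs to the set coded by $g(y,\bar y,\tau)$. For $i\ne j$, the formula $\psi(a_i,y_i;\tau_j)$ is equivalent to $\phi(a_i,b_j)$. We have found a ladder with one sequence in a set of level $<\alpha$, a contradiction.
\end{proof}

The theory may a priori still be unstable, since $M$ could contain arbitrarily long finite ladders. The next three lemmas show that \ref{ladder} is nevertheless enough for an analysis in the style of \cite{Hru}. The first is known \cite{BY,Pil}; we include the short proof.

\begin{lemma}\label{definable}
Assume that there is no ladder in $M$. Then every global type $p$ finitely satisfiable in $M$ is definable over $M$. Hence every type over $M$ is definable, its global heir is finitely satisfiable in $M$, and each $S_\phi(M)$ is countable.
\end{lemma}
\begin{proof}
Fix $\phi(x,w)$. There are finitely many $a_i\in M$ such that, for $b\in M$, the truth values of the $\phi(a_i,b)$ decide whether $\phi(x,b)\in p$. For otherwise we could choose inductively $b_j,b_j'\in M$ which agree on $a_i$ for $i<j$ and have $\phi(x,b_j)\wedge\neg\phi(x,b'_j)\in p$, and then $a_j\in M$ satisfying all these formulas up to index $j$. This would give a ladder. So some formula $d(w)$ over $M$ defines the $\phi$-part of $p|M$.

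Suppose that $\phi(x,b)\in p$ and $\neg d(b)$, for some $b\in\MM$. Choose alternately $a_i\in M$ satisfying $\phi(x,b)\wedge\bigwedge_{j<i}\neg\phi(x,b_j)$, and $b_i\in M$ satisfying $\neg d(w)\wedge\bigwedge_{l\le i}\phi(a_l,w)$. This is again a ladder. The case $\neg\phi(x,b)\in p$ and $d(b)$ is symmetric.
\end{proof}

\begin{lemma}\label{exist}
Let $M$ be tight and prime over a finite set $A_0$, and let $A_0\subseteq A=\acl(A)\subseteq M$. Every type over $A$ has a global extension which is definable over $A$ and finitely satisfiable in $M$.
\end{lemma}
\begin{proof}
Call a closed subset of $S(M)$ \emph{invariant} if it is preserved by $\Aut(M/A')$ for some finite $A'$ with $A_0\subseteq A'\subseteq A$. As $M$ is countable and atomic over $A'$, an element with finite orbit under this group lies in $A$.

Let $Z$ be a non-empty intersection of invariant closed sets, for instance the set of extensions of the given type. Fix $\phi$. Among the finite subintersections, take one whose image in the countable compact space $S_\phi(M)$ has least Cantor--Bendixson rank and degree. The finitely many points of top rank in this image lie in the image of every smaller finite subintersection, and hence in the image of $Z$. Pick one of them. Its orbit is finite, so its definition is over $A$. The types with this $\phi$-part form an invariant closed set meeting $Z$.

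Treating all formulas in turn, we obtain an extension to $M$ definable over $A$. Its heir is as required, by \ref{definable}.
\end{proof}

A definable set is \emph{internal} if it is contained in $\dcl(DB)$ for some finite $B$.

\begin{lemma}\label{internal}
With $M$ and $A$ as in \ref{exist}, let $a\in M\setminus A$. Then some $e\in\dcl(Aa)\setminus A$ belongs to an $A$-definable internal set.
\end{lemma}
\begin{proof}
Let $q$ be the extension of $\tp(a/A)$ given by \ref{exist}. It is not algebraic, since it is $A$-invariant and $a\notin A$. Let $a'\models q|M$. By tightness and the omitting types theorem, there is a non-empty set $\psi(D,a',m)$, with $m\in M$, which is disjoint from $M$. It is finite, and we may assume that all the sets $\psi(D,x,w)$ have at most $k$ elements.

Let $r$ be the extension of $\tp(m/A)$ given by \ref{exist}. Define $x\approx x'$ to mean that $\psi(D,x,w)=\psi(D,x',w)$ for $w\models r|Axx'$. This is an $A$-definable equivalence relation. Let $e$ be the code of the class of $a$.

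If $x\not\approx x'$, then $\psi(D,x,w)\ne\psi(D,x',w)$ for some $w\in M$, by finite satisfiability. By compactness, finitely many $w_1,\dots,w_l\in M$ suffice for all such pairs. The class of $x$ is thus determined by the finite sets $\psi(D,x,w_i)$, and the set of classes is internal.

Suppose that $e\in A$. Then $q$ contains the formula $x\approx a$. Take $w\models r|A$, then $x_1\models q|Aw$, and then $x_2\models q|\acl(Awx_1)$. A definable type commutes with a finitely satisfiable one, so $w\models r|Ax_1x_2$. Therefore $\psi(D,x_1,w)=\psi(D,x_2,w)$. Since $x_1w\equiv_A a'm$, this set contains some $y\notin\acl(Aw)$. But $x_2$ realizes $q$ over $Awy$, so $y$ belongs to $\{y':\psi(y',x,w)\in q\}$. This last set is $Aw$-definable and has at most $k$ elements, a contradiction.
\end{proof}

\begin{lemma}\label{iso}
Assume that $\tp(b/\bar d)$ is isolated for some independent $\bar d\in D^n$, and that $D\cap\acl(b)\subseteq\acl(\emptyset)$. Then $\tp(b)$ is isolated.
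\end{lemma}
\begin{proof}
Let $\theta(x,\bar d)$ isolate $\tp(b/\bar d)$. The set $\theta(b,D^n)$ is definable over $\acl(\emptyset)$ and contains $\bar d$, so it belongs to the generic type of $D^n$. The formula saying that $\theta(x,D^n)$ is generic isolates $\tp(b)$, because all independent $n$-tuples have the same type.
\end{proof}

\begin{thm}\label{sm}
A Kueker theory with a strongly minimal formula, possibly with parameters, is $\aleph_1$-categorical.
\end{thm}
\begin{proof}
By \ref{dense}, after naming a finite tuple we have a set $D$ as above. For finite $A$, the isolated types over $A$ in $D$ are algebraic. By \ref{key}, with $C=D\cap\acl(\emptyset)$, every tuple $b$ is isolated over $A$ together with a finite tuple from $D$ independent over $A$. This has two consequences. First, $D\cap\acl(b)$ has finite dimension. Second, by \ref{iso}, if $D\cap\acl(Ab)\subseteq\acl(A)$ then $\tp(b/A)$ is isolated. So an elementary extension of the prime model over $A$ with no new point in $D$ is atomic over $A$. By \ref{dense}(1), prime models over finite sets are tight.

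Fix a tuple $a$. Call a finite sequence $e_1,\dots,e_k$ in $\acl(a)$ an \emph{analysis} if each $e_i$ lies in an internal set definable over $e_{<i}$. Let $A$ be the set of elements occurring in analyses. Analyses can be concatenated and finite sets are internal, so $A$ is algebraically closed. It contains a basis $A_0$ of $D\cap\acl(a)$. As $\tp(a/A_0)$ is isolated, some prime model over $A_0$ contains $a$, and hence $A$. If $a\notin A$, then \ref{internal} gives an element outside $A$ which can be appended to an analysis. This is absurd, so $a$ occurs in an analysis.

An internal set has countably many types over any countable set. Counting the types of analyses one term at a time shows that the theory is $\omega$-stable. Now suppose that $N\prec N'$ and $D(N)=D(N')$. An internal set defined over $N$ has the same points in $N$ and in $N'$. Applying this along an analysis of any $a\in N'$, we get $N=N'$. Hence each model is prime over its set of points in $D$, and is determined by the dimension of this set.
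\end{proof}

\section{Theories with uniform finiteness}

In this section $T$ is a Kueker theory.

\begin{defi}
A \emph{definable ideal} on a definable set $X$ is a family $\mathcal I$ of definable subsets of $X$ such that:
\begin{itemize}
\item $\mathcal I$ contains the finite sets, does not contain $X$, and is closed under definable subsets and finite unions;
\item for some finite $A$, the set $X$ and all the sets $\{b:\phi(X,b)\in\mathcal I\}$ are definable over $\acl(A)$.
\end{itemize}
\end{defi}

The non-cofinal subsets of a linear order with no last element form a definable ideal. So do the sets not belonging to a given non-algebraic type definable over a finite set. So do the finite sets, if $\exists^\infty$ is eliminated. The next proof is a form of Keisler's end extension argument \cite{Kei}.

\begin{prop}\label{ideal}
If $T$ has a definable ideal, then it eliminates $\exists^\infty$ in all imaginary sorts.
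\end{prop}
\begin{proof}
Let $\mathcal I$, $X$ and $A$ be as above. Suppose that $\psi(y,w)$ has finite instances of unbounded size. A finite instance $Y$ has the following property: if $R\subseteq X\times Y$ is definable and all its fibres are in $\mathcal I$, then $\bigcup_{y\in Y}R_y\in\mathcal I$. This is a set of first-order conditions on $w$, so some infinite instance $Y=\psi(\MM,b)$ has the property too.

By \ref{dense} and \ref{tight}, there are an infinite definable $Z\subseteq Y$ and a countable $N\supseteq Ab$ which is tight over $Z$. We show by induction on the level that every $N$-definable $X'\subseteq X$ is in $\mathcal I$. Let $R\subseteq X'\times Z^n$ witness the level of $X'$. The fibres over points of $N$ are in $\mathcal I$, so all fibres are, by definability. Applying the property of $Y$ successively to the $n$ coordinates gives $X'\in\mathcal I$. By \ref{level} we get $X\in\mathcal I$, a contradiction.
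\end{proof}

Until Theorem \ref{main}, we assume that $\exists^\infty$ is eliminated in all sorts.

\begin{lemma}\label{mult}
Let $D$ be almost minimal over $\emptyset$. Then $D$ contains only finitely many non-algebraic types over $\acl(\emptyset)$.
\end{lemma}
\begin{proof}
Let $C=D\cap\acl(\emptyset)$. It is the set of points of $D$ in the prime model.

We first show that $\acl$ has the exchange property on $D$. If not, there are a formula $\phi(x,y,\bar b)$ on $D^2$ and a number $k$, with $\bar b$ in $D$, such that each $x$ is related to at most $k$ points $y$, while $\exists^\infty y\,\exists^\infty x\,\phi$ holds. This is a first-order statement, so we can take $\bar b$ in $C$. Then infinitely many $y\in C$ are related to a non-algebraic $x$, and each type of $x$ over $\bar b$ accounts for only finitely many of them. But the non-algebraic type of $D$ has only finitely many extensions to the algebraic tuple $\bar b$. This proves exchange.

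We write $\exists^\infty\bar y$ for $\exists^\infty y_1\cdots\exists^\infty y_n$. It expresses the existence of a solution independent over the parameters. Call an independent tuple from $D$ \emph{principal} if its type is isolated among the types of independent tuples.

Let $\bar b$ be principal, as witnessed by a formula $U$, and let $\phi(D,\bar b)$ be infinite. By exchange, the formula $\exists^\infty\bar x(U(\bar x)\wedge\phi(y,\bar x))$ has a non-algebraic solution, and hence infinitely many solutions in $C$. Each of these has a conjugate in $\phi(D,\bar b)$. So the non-algebraic types over $\bar b$ in $D$ are exactly the $C$-types. By induction on the length, every generic $C$-sequence is principal, and $D$ is almost algebraic over it.

Now let $\bar z$ be an independent pair. By \ref{key} it is isolated over a generic $C$-sequence $\bar a$ of some length $n$, and so $\bar z\in\acl(\bar a)$. Choose $\theta(\bar x,\bar y)\in\tp(\bar z,\bar a)$ such that:
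\begin{itemize}
\item $\theta(\bar x,\bar a)$ isolates $\tp(\bar z/\bar a)$;
\item $\theta$ implies that $\bar x$ is algebraic over $\bar y$;
\item $\theta$ implies a formula in $\bar y$ witnessing that $\bar a$ is principal.
\end{itemize}
Split $\bar a$ as $\bar a'\bar a''$, so that $\bar z\bar a'$ is a basis for $\bar a$. Then $\bar z$ satisfies $\exists^\infty\bar y'\exists\bar y''\,\theta(\bar x,\bar y',\bar y'')$. Any independent pair $\bar z'$ satisfying this formula has a witness $\bar y$ of dimension $n$. Then $\bar y\equiv\bar a$, and so $\bar z'\equiv\bar z$. Thus every independent pair is principal. By compactness, there are finitely many types of independent pairs.

If the lemma were false, there would be $\emptyset$-definable finite equivalence relations $E_0\supseteq E_1\supseteq\cdots$ on $D$, with $E_{i+1}$ splitting some infinite class of $E_i$ into at least two infinite classes. Independent pairs in $E_i\setminus E_{i+1}$ would give infinitely many types.
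\end{proof}

So, after naming an algebraic element, an almost minimal set has an infinite $\emptyset$-definable subset all of whose $\acl(\emptyset)$-definable subsets are finite or cofinite. It remains to deal with parameters outside $\acl(\emptyset)$. We do so by applying Section 2 to an induced structure.

\begin{lemma}\label{count}
Let $Z$ be almost algebraic over a finite set $B$, and let $\phi(x,w)$ be a formula over $B$. As $b$ ranges over $Z(\MM)$, there are only countably many sets $\phi(Z\cap\acl(B),b)$.
\end{lemma}
\begin{proof}
We may assume that $B=\emptyset$ and that $Z$ is infinite. By \ref{mult}, we may also assume that there is an infinite $\emptyset$-definable $D'\subseteq Z$ all of whose $\acl(\emptyset)$-definable subsets are finite or cofinite. Let $T'$ be the theory of $Z$ equipped with all its $\emptyset$-definable relations. The set $Z_0=Z\cap\acl(\emptyset)$ consists of the points of $Z$ in the prime model of $T$, so it is a model of $T'$. Since $\exists^\infty$ is eliminated, $D'$ is strongly minimal in $T'$. It has infinitely many algebraic points.

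Let $z\in Z\setminus Z_0$, so that $\tp(z)$ is not isolated. By \ref{key}, applied in $T$, the element $z$ is isolated over an independent tuple from $D'$. By \ref{iso}, applied in $T'$, the set $\acl(z)$ contains a non-algebraic point of $D'$. So the model $Z_0$ of $T'$ is tight over $D'$. We conclude by \ref{ladder} and \ref{definable}.
\end{proof}

\begin{prop}\label{getsm}
The theory $T$ has a strongly minimal formula.
\end{prop}
\begin{proof}
By \ref{dense} and \ref{mult}, after naming a finite tuple we have a set $D$, almost minimal over $\emptyset$, all of whose $\acl(\emptyset)$-definable subsets are finite or cofinite. Let $C=D\cap\acl(\emptyset)$. By \ref{tight}, choose $N$ tight over $D$ with $D(N)=C$. Note that $D$ is almost algebraic over every finite subset of $N$. Fix a formula $\phi(y,w)$ with $y\in D$, and let $w$ range over the sort $P_0$ of codes of the sets $\phi(D,w)$.

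We claim that if $B\subseteq N$ is finite and $P\subseteq P_0$ is $B$-definable, then $P$ is almost algebraic over $B$. We use induction on the level of $P$. The case of a finite set is clear.

Let $R\subseteq P\times D^n$ witness the level of $P$, and let $B'\supseteq B$ be a finite subset of $N$ over which $R$ is defined. An isolated type over $B'$ in $P$ is realized by some $b\in N$, which lies in a fibre $R_c$ with $c\in C^n$. As $c$ is algebraic, $\tp(b/B'c)$ is isolated, and so $b\in\acl(B')$ by the induction hypothesis. Thus $P$ is almost algebraic over $B'$. By \ref{count}, applied to the disjoint union of $D$ and $P$, there are only countably many sets $\phi(C,b)$ with $b\in P(\MM)$.

Now let $b\in P(N)$ have an isolated type over $B$. The orbit of $\phi(C,b)$ under the profinite group $\Aut(\acl(B)/B)$ is compact and countable, and therefore finite. Choose a finite tuple $\bar c$ from $C$ on which the members of this orbit are pairwise distinct. The type $\tp(b/B\bar c)$ is isolated. All its realizations in $N$ define the same subset of $C=D(N)$, so they are equal. Hence $b\in\acl(B)$, which proves the claim.

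Taking $B=\emptyset$ and $P=P_0$, we see that every instance of $\phi$ with parameters in the prime model is finite or cofinite in $D$. Since $\exists^\infty$ is eliminated, the same holds in $\MM$.
\end{proof}

\begin{thm}\label{main}
For a Kueker theory $T$, the following are equivalent:
\begin{enumerate}
\item $T$ is $\aleph_1$-categorical.
\item $T$ eliminates $\exists^\infty$.
\item $T$ has a definable ideal.
\item $T$ has a strongly minimal formula, possibly with parameters.
\end{enumerate}
\end{thm}
\begin{proof}
(1) $\Rightarrow$ (2) is classical, and (2) $\Rightarrow$ (3) is clear. Propositions \ref{ideal} and \ref{getsm} give (3) $\Rightarrow$ (4), and Theorem \ref{sm} gives (4) $\Rightarrow$ (1).
\end{proof}

\begin{cor}\label{simple}
Kueker's conjecture holds for simple theories, and for theories in which some finite set has infinite definable closure in the home sort.
\end{cor}
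\begin{proof}
A simple Kueker theory eliminates $\exists^\infty$, by \cite{Sha}. In a Kueker theory with $\dcl(\emptyset)$ infinite, every non-algebraic formula belongs to a strongly minimal type, by \cite{Tan}. In both cases Theorem \ref{main} applies.
\end{proof}

\section{Ordered structures and $NIP$ theories}

We continue to assume that $T$ is a Kueker theory, but no longer that it eliminates $\exists^\infty$. The first lemma is related to the types directed by constants of \cite{Tan2}.

\begin{lemma}\label{poset}
There is no $\emptyset$-definable partial order with a chain $c_0<c_1<\cdots$ in $\acl(\emptyset)$ such that each $c_k$ has only finitely many elements below it.
\end{lemma}
\begin{proof}
Assume that there is one, and fix a non-principal ultrafilter on $\omega$. Let $b$ realize the limit of the types of the $c_k$ over $\acl(\emptyset)$, and let $a$ realize their limit over $\acl(b)$. The set $C=\{c\in\acl(\emptyset):c<a\}$ is infinite and invariant over $a$. By \ref{key}, there is a tuple $\bar a$ of elements smaller than $a$ such that $\tp(b/a\bar a)$ is isolated, say by $\theta(z,a,\bar a)$.

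If the set $\theta(\MM,a,\bar a)$ has a minimal element, then all its elements are minimal. So this set is either an antichain or has no minimal element. The existence of a tuple $\bar a$ below $a$, with this property and with $\theta(b,a,\bar a)$, is expressed by a formula of $\tp(a/b)$. Hence there are $k$ and a tuple $\bar c$ below $c_k$ such that $\theta(\MM,c_k,\bar c)$ contains $b$, and is either an antichain or has no minimal element.

But $\bar c$ is algebraic, so this set contains $c_l$ for infinitely many $l$. It is therefore not an antichain. It also has a minimal element, since there are finitely many elements below $c_l$.
\end{proof}

\begin{cor}\label{cover}
Let $B$ be finite, and let $\mathcal F$ be a family of finite subsets of $\acl(B)$ defined by instances of one formula. Then there is no infinite set each finite subset of which is contained in a member of $\mathcal F$.
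\end{cor}
\begin{proof}
We may assume that $B=\emptyset$. If there were such a set, some sequence $F_k\in\mathcal F$ would converge pointwise to an infinite subset $F$ of $\acl(\emptyset)$. Each set $F_k\cap F$ equals $F_k\cap F_l$ for large $l$, so these sets are instances of one formula. Some subsequence of them is strictly increasing. Their codes, in the set of all instances of that formula ordered by inclusion, contradict \ref{poset}.
\end{proof}

By a $\bigvee$-definable relation we mean a union of definable relations. For a linear quasi-order $\le$, we write $x\sim y$ for $x\le y\le x$, and $x<y$ for $\neg(y\le x)$.

\begin{prop}\label{order}
Let $A$ be finite and $X$ an $A$-definable set. A linear quasi-order on $X$ which is $\bigvee$-definable over $A$ has only finitely many $\sim$-classes.
\end{prop}
\begin{proof}
Assume that there are infinitely many classes. By compactness, there is an $A$-definable relation $R$ contained in $\le$ such that $xRy$ or $yRx$ for all $x,y\in X$. Thus $x<y$ implies $xRy$, which implies $x\le y$.

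Apply \ref{dense}(2) to the family of sets meeting finitely many classes. We get a finite $B\supseteq A$ and a $B$-definable $Y\subseteq X$ meeting infinitely many classes, such that each isolated type over $B$ in $Y$ meets finitely many. Since automorphisms preserve the order, each class met by such a type is fixed by $\Aut(\MM/B)$. Let $\Sigma(z)$ say that $z\in Y$ and that $z$ lies in none of these countably many classes. This is a partial type over $B$, omitted in the prime model. It is consistent, because by compactness $Y$ meets uncountably many classes. As in \ref{tight}, there is a countable $N\supseteq B$ omitting $\Sigma$ such that every proper elementary extension of $N$ realizes $\Sigma$.

We claim that there are an infinite $N$-definable set $D$ and a formula $\theta(z,y)$ over $N$, implying $z\in Y$, with two properties. First, $\theta(\MM,y)\neq\emptyset$ for all $y\in D$. Second, each formula of $\Sigma$ holds throughout $\theta(\MM,y)$ for all but finitely many $y\in D$. Indeed, if not, we can treat each $\theta$ in turn and build a decreasing sequence of infinite $N$-definable sets such that, for $c\notin N$ in their intersection, no formula over $Nc$ isolates $\Sigma$. The omitting types theorem then contradicts the choice of $N$.

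By \ref{dense}, we may assume that $D$ is almost minimal over a finite $B'\subseteq N$ which contains $B$ and the parameters of $\theta$. Strengthening $\theta$ and removing finitely many points from $D$, we may also assume that $\theta(z,y)$ isolates a type over $B'y$ when $y\in D\setminus\acl(B')$. All the solutions $z$, for all such $y$, then realize one type $r\in S(B')$, and $r$ extends $\Sigma$.

The class of any $u\in Y(N)$ is fixed by $\Aut(\MM/B)$ and contains no realization of $r$. So $u$ is either below all realizations of $r$ or above all of them. For each $y\in D\cap\acl(B')$, choose $z_y\in N$ with $\theta(z_y,y)$. Reversing the order if necessary, there is an infinite set $L$ of such $y$ for which $z_y$ is below the realizations of $r$.

For $u=z_y$ with $y\in L$, consider the sets
\[F_u=\{y'\in D:\exists z\,(\theta(z,y')\wedge zRu)\},\qquad G_u=\{y'\in D:\exists z\,(\theta(z,y')\wedge\neg\, uRz)\}.\]
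Both are contained in $\acl(B')$, and hence finite. Given $y_1,\dots,y_k\in L$, choose $y\in L$ outside all the sets $G_{z_{y_i}}$. Then $z_{y_i}Rz_y$ for each $i$, so that $y_1,\dots,y_k\in F_{z_y}$. This contradicts \ref{cover}.
\end{proof}

\begin{fact}[\cite{Sim2}]\label{simon}
In an unstable $NIP$ theory there are a finite set $A$, an $A$-definable set, and a linear quasi-order on it which is $\bigvee$-definable over $A$ and has infinitely many classes.
\end{fact}

\begin{thm}
Let $T$ be a countable complete $NIP$ theory all of whose uncountable models are $\aleph_0$-saturated. Then $T$ is $\aleph_0$-categorical or $\aleph_1$-categorical.
\end{thm}
\begin{proof}
Assume that $T$ is not $\aleph_0$-categorical. By \ref{order} and \ref{simon}, it is stable. So it is $\aleph_1$-categorical, by \cite{Hru} or by Corollary \ref{simple}.
\end{proof}

\begin{rem}
We have not proved the conjecture in full. By Theorem \ref{main}, what remains is exactly to show that every Kueker theory has a definable ideal. A counterexample would have the independence property, would not be simple, and would not eliminate $\exists^\infty$. Its finite sets would have finite definable closure, and no non-algebraic global type would be definable over the algebraic closure of a finite set.
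\end{rem}

\begin{thebibliography}{99}
\bibitem{BY} I. Ben Yaacov, Model theoretic stability and definability of types, after A. Grothendieck, \emph{Bull. Symb. Log.} 20 (2014).
\bibitem{Bue} S. Buechler, Kueker's conjecture for superstable theories, \emph{J. Symb. Log.} 49 (1984).
\bibitem{HHM} D. Haskell, E. Hrushovski and D. Macpherson, \emph{Stable domination and independence in algebraically closed valued fields}, Cambridge University Press, 2008.
\bibitem{HeHM} B. Herwig, E. Hrushovski and D. Macpherson, Interpretable groups, stably embedded sets, and Vaughtian pairs, \emph{J. London Math. Soc.} 68 (2003).
\bibitem{Hru} E. Hrushovski, Kueker's conjecture for stable theories, \emph{J. Symb. Log.} 54 (1989).
\bibitem{Kei} H. J. Keisler, \emph{Model theory for infinitary logic}, North-Holland, 1971.
\bibitem{Pil} A. Pillay, Generic stability and Grothendieck, \emph{South Amer. J. Log.} 2 (2016).
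\bibitem{Sha} Z. Shami, On Kueker simple theories, \emph{J. Symb. Log.} 70 (2005).
\bibitem{Sim} P. Simon, On dp-minimal ordered structures, \emph{J. Symb. Log.} 76 (2011).
\bibitem{Sim2} P. Simon, Linear orders in NIP structures, \emph{Adv. Math.} 393 (2021).
\bibitem{Tan2} P. Tanovi\'c, Types directed by constants, \emph{Ann. Pure Appl. Logic} 161 (2010).
\bibitem{Tan} P. Tanovi\'c, On Kueker's conjecture, \emph{J. Symb. Log.} 77 (2012).
\bibitem{TZ} K. Tent and M. Ziegler, \emph{A course in model theory}, Cambridge University Press, 2012.
\end{thebibliography}

\end{document}
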